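\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dl}{\underline{d}_\mu}
\newcommand{\A}[1]{\textup{\textbf{(#1)}}}
\newtheorem{THM}{Theorem}
\newtheorem{PROP}{Proposition}
\newtheorem{LEM}{Lemma}
\theoremstyle{remark}
\newtheorem{REM}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Dimension of Exit Distributions]{The Dimension of Exit Distributions for Diffusions with Rough Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d_n$ be the supremum of the Hausdorff dimensions of harmonic measures in $\R^n$. Take any uniformly elliptic operator with measurable coefficients, in divergence or non-divergence form, and any bounded domain. We prove that the exit distribution can have dimension larger than $d_n$ only on the set where the mean oscillation of the coefficients fails to vanish. In the plane, this extends the theorems of Makarov and of Jones and Wolff to VMO coefficients, and the latter theorem to coefficients of bounded variation. For divergence form operators, no lower order of differentiability in $L^1$ is sufficient.
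\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setting.}
Let $\Omega\subset\R^n$, $n\ge2$, be a bounded domain and let $x_0\in\Omega$. No regularity is required of $\partial\Omega$. We are interested in the law of the point at which a solution of
\begin{equation}\label{SDE}
dX_t=b(X_t)\,dt+\sigma(X_t)\,dW_t,\qquad X_0=x_0,
\end{equation}
first leaves $\Omega$. Here $W$ is an $n$-dimensional Brownian motion, the coefficients are bounded and measurable, and $\sigma\sigma^*$ is uniformly elliptic. We also treat the divergence form counterpart of this law, the elliptic measure of the equation
\begin{equation}\label{DIV}
\dv(a\nabla u)=0\quad\text{in }\Omega .
\end{equation}
Both will be called \textit{exit distributions}. The dimension $\dim\mu$ of a measure $\mu$ is the least Hausdorff dimension of a Borel set that carries it.

For Brownian motion the exit distribution is harmonic measure. Put
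\[
d_n:=\sup\{\dim\omega:\ \omega\text{ is a harmonic measure of a bounded domain of }\R^n\}\ \ge\ n-1.
\]
Makarov \cite{Mak} proved that the harmonic measure of a simply connected planar domain has dimension $1$ and charges no set of dimension less than $1$. Jones and Wolff \cite{JW} proved that $d_2=1$; see \cite{Wol93} for a refinement. In space, $d_n<n$ by Bourgain \cite{Bou} and $d_3>2$ by Wolff \cite{Wol95}. We refer to \cite{ABG,Gap,Drop} for recent upper bounds on $d_n$.

The planar theorems fail for general measurable coefficients: Sweezy \cite{Swe} constructed elliptic measures of dimension arbitrarily close to $2$. This raises the question of how much regularity they need. Guill\'en-Mola, Prats and Tolsa \cite{GPT} obtained a carrier of $\sigma$-finite length for \eqref{DIV} when $a$ is Lipschitz and $\Omega$ is Reifenberg flat with small constant. Guill\'en-Mola \cite{Gui} used quasiconformal maps to prove versions of the planar theorems, with bounds that depend on the ellipticity. His results apply when $a$ is symmetric with determinant one, or when $\Omega$ satisfies the capacity density condition. Both works concern divergence form operators in the plane. We know of no earlier version of these theorems for \eqref{SDE} with a merely continuous $\sigma$.

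Our aim is to answer the question in arbitrary domains, for both equations and in every dimension. The main obstacle is that the exit distribution need not be absolutely continuous with respect to harmonic measure. It can be singular even in a smooth domain with continuous coefficients, see \cite{CFK,MM}.

We freeze the coefficients in Dynkin's formula, one ball at a time. Where their mean oscillation is small, the occupation density of the stopped process is then close to a nonnegative subharmonic function, whose Riesz measure is close to the exit distribution. Dimension does not pass to weak limits, but a bound $\mu(B(y,s))\le s^\alpha$ on a set of fixed positive mass does. The proof consists in finding balls in which such a bound holds with uniform constants, and in showing that the limiting subharmonic function vanishes on the set in question.

Several of the tools have a history. Blow-ups of elliptic measure with VMO coefficients were studied, for two-phase problems, by Azzam and Mourgoglou \cite{AM}, following Kenig, Preiss and Toro \cite{KPT}. Our selection of scales is in the spirit of Pliss's lemma \cite{Pli} and of Furstenberg's microsets \cite{Fur}. The use of a generic dyadic grid and of a martingale law of large numbers in Section \ref{SEC_LOW} follows Hochman and Shmerkin \cite{HS}.

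\subsection{Assumptions and Main Results.}
Fix $\Lambda\ge1$. The Borel functions $a:\R^n\to\R^n\otimes\R^n$ and $b:\R^n\to\R^n$ are subject to two conditions.
\begin{trivlist}
\item[\A{A1}] \textbf{(Boundedness).} $|a(x)|\le\Lambda$ and $|b(x)|\le\Lambda$ for all $x$.
\item[\A{A2}] \textbf{(Ellipticity).} $\langle a(x)\xi,\xi\rangle\ge\Lambda^{-1}|\xi|^2$ for all $x,\xi$.
\end{trivlist}
The exit distribution $\mu$ is one of the following probability measures on $\partial\Omega$.
\begin{trivlist}
\item[\A{N}] \textbf{(Non-divergence form).} We have $a=\frac12\sigma\sigma^*$, $X$ is any weak solution of \eqref{SDE}, and $\mu$ is the law of $X$ at its first exit time from $\Omega$. Uniqueness in law is not assumed.
\item[\A{D}] \textbf{(Divergence form).} The matrix $a$ need not be symmetric, and $\mu=\omega^{x_0}_\Omega$. Here $\int\varphi\,d\omega^x_\Omega=u(x)$ for $\varphi\in C^2_c(\R^n)$, where $u$ solves \eqref{DIV} and $u-\varphi\in H^1_0(\Omega)$.
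\end{trivlist}
We write \A{A} for \A{A1}, \A{A2} and either of \A{N}, \A{D}.

Let $a_B$ be the mean of $a$ over an open ball $B$. The regularity of $a$ enters only through
\[
\osc(x,r):=\frac1{|B(x,r)|}\int_{B(x,r)}|a-a_{B(x,r)}|,\qquad
\osc(x):=\limsup_{r\to0}\osc(x,r),\qquad \Sigma:=\{\osc>0\}.
\]
The set $\Sigma$ contains no Lebesgue point of $a$, and it is empty if $a$ is continuous or locally VMO. The lower local dimension of $\mu$ is
\[
\dl(x):=\liminf_{r\to0}\frac{\log\mu(B(x,r))}{\log r}.
\]
Recall that $\{\dl\le\alpha\}$ has Hausdorff dimension at most $\alpha$, and that the restriction of $\mu$ to $\{\dl\ge\alpha\}$ charges no set of dimension less than $\alpha$ \cite[Chapters 2 and 10]{Fal}.

Unless stated otherwise, $C$ and $c$ are positive constants that depend only on $n$ and $\Lambda$.

\begin{THM}[Upper Bound in Arbitrary Domains]\label{T1}
For every $\delta>0$ there is $\varepsilon=\varepsilon(n,\Lambda,\delta)>0$ such that, under \A{A},
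\[
\dl(x)\le d_n+\delta\qquad\text{for $\mu$-almost every $x$ with }\osc(x)<\varepsilon .
\]
Hence the restriction of $\mu$ to $\R^n\setminus\Sigma$ is carried by a set of dimension at most $d_n$, and
\[
\dim\mu\le\max(d_n,\dim\Sigma).
\]
\end{THM}

\begin{THM}[Lower Bound in Simply Connected Domains]\label{T2}
For every $\delta>0$ there is $\varepsilon=\varepsilon(\Lambda,\delta)>0$ such that, under \A{A}, if $n=2$ and $\Omega$ is simply connected,
\[
\dl(x)\ge1-\delta\qquad\text{for $\mu$-almost every $x$ with }\osc(x)<\varepsilon .
\]
Together with Theorem \ref{T1}, this gives $\dl=1$ at $\mu$-almost every point outside $\Sigma$.
\end{THM}

\begin{THM}[Sharp Bound under Fractional Differentiability]\label{T3}
Let $\theta\in(0,1]$ and $p\in[1,\infty)$. Assume \A{A}, and that for every ball $B$
\begin{equation}\label{NIK}
\int_B|a(x+h)-a(x)|^p\,dx=O(|h|^\theta)\qquad\text{as }h\to0 .
\end{equation}
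Then $\dim\mu\le\max(d_n,n-\theta)$. In case \A{D}, this number is the supremum of $\dim\mu$ over all bounded domains and all bounded uniformly elliptic matrices that satisfy \eqref{NIK}.
\end{THM}

\begin{REM}[On the constants]
The number $\varepsilon$ comes from a compactness argument and is not explicit. For $n\ge3$ we do not determine $d_n$. Theorem \ref{T1} says that any upper bound for it holds, with no loss, for variable coefficients.
\end{REM}

\subsection{Some Consequences.}

\subsubsection{Continuous and VMO Coefficients.}
Here $\Sigma=\emptyset$, so that $\dim\mu\le d_n$ in every bounded domain. In the plane $\dim\mu\le1$, and if $\Omega$ is simply connected, $\mu$ charges no set of dimension less than $1$. No modulus of continuity is needed.

\subsubsection{Discontinuous Media.}
Condition \eqref{NIK} holds with $\theta=1$ if $a$ is locally of bounded variation, or locally in $W^{s,p}$ with $0<s\le1$ and $sp\ge1$, for instance in $H^{1/2}$. The Jones--Wolff bound therefore holds for all these coefficients. By Theorem \ref{T3}, it fails in case \A{D} for every $\theta<1$.

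\subsubsection{Perturbed Coefficients.}
If $a_0$ is continuous and $a$ is measurable, then $\osc(x)\le2\|a-a_0\|_\infty$ everywhere. So $\dim\mu\le d_n+o(1)$ as $\|a-a_0\|_\infty\to0$ with $\Lambda$ fixed, uniformly over all domains.

\medskip
Section \ref{SEC_FREEZE} compares the exit distribution with the occupation measure. Section \ref{SEC_STAB} deduces the three theorems, with the same arguments for \A{N} and \A{D}.

\section{Freezing the Coefficients in Dynkin's Formula}\label{SEC_FREEZE}

We use the De Giorgi--Nash--Moser estimates \cite[Chapter 8]{GT} and the basic theory of capacity \cite{HKM} without further comment. Sobolev functions are taken quasicontinuous.

\subsection{Occupation and Exit Measures.}
Fix a closed ball $B_0\subset\Omega$ centered at $x_0$ and put $r_0:=\min(1,\dist(B_0,\R^n\setminus\Omega))$. To each domain $U$ with $B_0\subset U\subset\Omega$ we attach a finite measure $G_U$ on $U$ and a probability measure $\mu_U$ on $\partial U$. Below, $\varphi\in C^2_c(\R^n)$ vanishes on $B_0$.

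\begin{trivlist}
\item[-] Under \A{N}, let $\tau_U$ be the exit time from $U$, which has finite mean. Let $\mu_U$ be the law of $X_{\tau_U}$ and put $G_U(E):=\E\int_0^{\tau_U}\mathbf 1_E(X_t)\,dt$. It\^o's formula gives
\begin{equation}\label{DYN_N}
\int\varphi\,d\mu_U=\int\mathcal L\varphi\,dG_U,\qquad \mathcal L\varphi:=\Tr(aD^2\varphi)+\langle b,\nabla\varphi\rangle .
\end{equation}
\item[-] Under \A{D}, let $\mu_U:=|B_0|^{-1}\int_{B_0}\omega^x_U\,dx$ and $G_U:=g_U\,dx$. Here $g_U\in H^1_0(U)$, extended by zero, is defined by $\int\langle a\nabla v,\nabla g_U\rangle=|B_0|^{-1}\int_{B_0}v$ for all $v\in H^1_0(U)$. It is bounded and nonnegative. Taking $v=u-\varphi$, where $u$ is the solution in $U$ with boundary values $\varphi$, we get
\begin{equation}\label{DYN_D}
\int\varphi\,d\mu_U=-\int\langle a\nabla\varphi,\nabla g_U\rangle .
\end{equation}
So $g_U$ is a subsolution of $\dv(a^*\nabla\,\cdot\,)$ outside $B_0$. By Harnack's inequality, each of $\mu_\Omega$ and $\omega_\Omega^{x_0}$ is at most a constant times the other. We may therefore take $\mu=\mu_\Omega$ from now on.
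\end{trivlist}

Put $G:=G_\Omega$. If $U$ increases to $\Omega$ along a sequence of relatively compact subdomains, then
\begin{equation}\label{EXH}
G_U\to G\ \text{ in total variation},\qquad \mu_U\to\mu\ \text{ weakly}.
\end{equation}
Under \A{N}, this holds because $\tau_U\uparrow\tau_\Omega$. Under \A{D}, it follows from \eqref{DYN_D}, since $g_U\to g_\Omega$ in $H^1$ by C\'ea's lemma.

We measure the size of the pair in a ball by
\[
m_U(y,r):=r^{-2}G_U(B(y,r)),\qquad \Pi_U(y,r):=m_U(y,r)+\mu_U(B(y,r)),
\]
and omit the subscript when $U=\Omega$.

\begin{LEM}[The frozen formula]\label{L_FROZEN}
Let $y\notin\Omega$, $2r\le r_0$, $B=B(y,r)$ and $\varphi\in C^2_c(B)$. Then
\[
\Big|\int\varphi\,d\mu_U-\int\Tr(a_BD^2\varphi)\,dG_U\Big|
\le C\big(\osc(y,r)^{1/n}+r\big)\,r^2\|D^2\varphi\|_\infty\,\Pi_U(y,2r).
\]
\end{LEM}

\begin{proof}
Note that $\|\nabla\varphi\|_\infty\le Cr\|D^2\varphi\|_\infty$.

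Under \A{D}, the left-hand side equals $|\int\langle(a-a_B)\nabla\varphi,\nabla g_U\rangle|$. Caccioppoli's inequality and the local boundedness of subsolutions give $\|\nabla g_U\|_{L^2(B)}\le Cr^{-1-n/2}G_U(2B)$. Since $a$ is bounded, $\|a-a_B\|_{L^2(B)}\le Cr^{n/2}\osc(y,r)^{1/2}\le Cr^{n/2}\osc(y,r)^{1/n}$. The Cauchy--Schwarz inequality concludes.

Under \A{N}, the drift in \eqref{DYN_N} contributes at most $Cr\|D^2\varphi\|_\infty G_U(B)$. Put $f:=|a-a_B|\mathbf 1_B$, so that $\|f\|_{L^n}\le Cr\osc(y,r)^{1/n}$. It remains to prove
\begin{equation}\label{RH}
\int f\,dG_U\le Cr\|f\|_{L^n}\,\Pi_U(y,2r).
\end{equation}
Let $S_1<T_1<S_2<\cdots$ be the successive times at which $X$ hits $\overline B$ and then leaves $\frac32B$. Let $\mathcal N:=\#\{i:S_i<\tau_U\}$. Krylov's estimate \cite[Section 2.2]{Kry}, after scaling, states that on $\{S_i<\infty\}$
\[
\E\Big[\int_{S_i}^{T_i}f(X_t)\,dt\,\Big|\,\mathcal F_{S_i}\Big]\le Cr\|f\|_{L^n}.
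\]
So $\int f\,dG_U\le Cr\|f\|_{L^n}\E\mathcal N$. Call the $i$-th excursion long if $T_i-S_i\ge cr^2$. For small $c$, Doob's inequality shows that this has conditional probability at least $\frac12$ given $\mathcal F_{S_i}$. Each long excursion completed by time $\tau_U$ spends a time at least $cr^2$ in $2B$. At most one excursion is in progress at time $\tau_U$, and then $X_{\tau_U}\in2B$. Hence $\frac12\E\mathcal N\le(cr^2)^{-1}G_U(2B)+\mu_U(2B)$, which gives \eqref{RH}.
\end{proof}

The next estimate is a version, for a stopped process, of the doubling property of Green's functions, cf.\ Fabes and Stroock \cite{FS}.

\begin{LEM}[Doubling up to the exit mass]\label{L_DOUB}
Let $y\notin\Omega$, $4r\le r_0$ and $B=B(y,r)$. Then
\[
G_U(2B)\le C\,G_U(B)+Cr^2\mu_U(4B).
\]
\end{LEM}

\begin{proof}
Under \A{N}, take $\varphi(x)=(1-|z|^2)_+^q$ with $z=(x-y)/(3r)$. For $|z|<1$,
\[
9r^2\mathcal L\varphi=2q(1-|z|^2)^{q-2}\big\{2(q-1)\langle az,z\rangle-(1-|z|^2)(\Tr a+3r\langle b,z\rangle)\big\}.
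\]
If $q=q(n,\Lambda)\ge3$ is large, then $r^2\mathcal L\varphi$ is at least $-C$ on $B$, at least $c$ on $2B\setminus B$, and nonnegative elsewhere. Now apply \eqref{DYN_N}.

Under \A{D}, let $h$ solve $\dv(a^*\nabla h)=0$ in $4B$ with $w:=h-g_U\in H^1_0(4B)$. By \eqref{DYN_D},
\begin{equation}\label{EQ_W}
\int\langle a\nabla v,\nabla w\rangle=\int v\,d\mu_U,\qquad v\in H^1_0(4B).
\end{equation}
In particular $w\ge0$, and so $h\ge0$. Choose $v$ with $-\dv(a\nabla v)=1$. Then $0\le v\le Cr^2$, and \eqref{EQ_W} gives $\int w\le Cr^2\mu_U(4B)$. By Harnack's inequality,
\[
G_U(2B)\le\int_{2B}h\le C\int_Bh\le C\,G_U(B)+Cr^2\mu_U(4B).\qedhere
\]
\end{proof}

\subsection{Decay of the Occupation Measure at the Boundary.}
The complement of $\Omega$ may be very thin, so no uniform decay holds at individual boundary points. It does hold on average with respect to a sufficiently spread out measure.

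\begin{LEM}[Decay on average]\label{L_DECAY}
There are $\varepsilon_0>0$ and $L\ge1$, depending only on $n$ and $\Lambda$, with the following property. Let $Ls\le\min(\varepsilon_0,r_0)$. Let $K\subset\partial\Omega$ be compact, with $\osc(y,t)\le\varepsilon_0$ for $y\in K$ and $t\le Ls$. Let $\nu$ be a measure on $K$ with $\nu(B(x,t))\le t^{n-1}$ for all $x\in\R^n$ and $t>0$. Then
\[
\int G(B(y,s))\,d\nu(y)\le Cs^{n+1}\mu\big(K+\overline B(0,Ls)\big).
\]
\end{LEM}

\begin{proof}
Let $R$ be the least power of $2$ larger than $2\Lambda$, and put $L:=4R$ and $M:=4R^{2n}$. Fix $U\Subset\Omega$, $y\in K$ and $t\le s$. Let $\bar a$ be the symmetric part of $a_{B(y,Rt)}$. Take a smooth $\zeta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put
\[
f(z):=\zeta\big(\Lambda^{-1/2}|\bar a^{-1/2}z|\big),\qquad \tilde f(z):=(RM)^nf(RMz).
\]
Then $f=1$ on $B(0,1)$, $f$ is supported in $B(0,R)$, and $\tilde f$ is supported in $B(0,1/M)$. The two functions have the same integral and are radial in the variable $\bar a^{-1/2}z$. By Newton's theorem there is $\psi\in C_c^\infty(B(0,R))$ with $\Tr(\bar aD^2\psi)=f-\tilde f$ and $\|\psi\|_{C^2}\le C$.

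Lemma \ref{L_FROZEN}, applied in $B(y,Rt)$ to $\psi((\cdot-y)/t)$, gives
\[
m_U(y,t)\le R^nM^{n-2}m_U(y,t/M)+C\mu_U(B(y,Rt))+C(\varepsilon_0^{1/n}+\varepsilon_0)\,\Pi_U(y,2Rt).
\]
Repeated use of Lemma \ref{L_DOUB} gives $\Pi_U(y,2Rt)\le Cm_U(y,t)+C\mu_U(B(y,Lt))$. We fix $\varepsilon_0$ so small that the resulting coefficient of $m_U(y,t)$ on the right is at most $\frac12$. Since $2R^n=M^{1/2}$, we obtain
\[
m_U(y,t)\le M^{n-3/2}m_U(y,t/M)+C\mu_U(B(y,Lt)).
\]
The measure $G_U$ vanishes near $y$, because $U\Subset\Omega$. Iteration therefore yields
\[
m_U(y,s)\le C\sum_{j\ge0}M^{j(n-3/2)}\mu_U\big(B(y,LM^{-j}s)\big).
\]
By Fubini's theorem, $\int\mu_U(B(y,t))\,d\nu(y)\le t^{n-1}\mu_U(K+\overline B(0,Ls))$ for $t\le Ls$. Integrating in $\nu$ and summing the series $\sum M^{-j/2}$, we get the statement for the pair $(G_U,\mu_U)$. Finally let $U$ increase to $\Omega$, and use \eqref{EXH} and the fact that $K+\overline B(0,Ls)$ is closed.
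\end{proof}

In a simply connected planar domain there is a pointwise estimate, with no condition on the oscillation.

\begin{LEM}[Decay in simply connected domains]\label{L_SC}
Let $n=2$ and let $\Omega$ be simply connected. If $y\notin\Omega$ and $4r\le r_0$, then $m(y,r)\le C\mu(B(y,4r))$.
\end{LEM}

\begin{proof}
Put $B=B(y,r)$. Every loop that winds around $y$ meets $\R^2\setminus\Omega$.

Under \A{N}, define $S_i,T_i,\mathcal N$ as in the proof of Lemma \ref{L_FROZEN}, with $3B$ in place of $\frac32B$. An excursion has conditional mean duration at most $Cr^2$, so $G(B)\le Cr^2\E\mathcal N$. By the support theorem \cite[Theorem I.8.5]{Bass}, the process stays within a given distance of a given continuous path with probability bounded below. The bound depends only on $\Lambda$, on that distance, and on the duration and modulus of continuity of the path. By scaling, each excursion thus contains a loop around $y$ with conditional probability at least $c$. If such an excursion starts before $\tau_\Omega$, it contains $\tau_\Omega$. Hence $c\,\E\mathcal N\le\mu(4B)$.

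Under \A{D}, take $h$ and $w$ as in \eqref{EQ_W} with $U=\Omega$, and put $\lambda:=\inf_Bh$. Then $w=h\ge\lambda$ quasi-everywhere on $B\setminus\Omega$. This set meets every circle of center $y$ and radius less than $r$, so its capacity relative to $4B$ is at least $c$. Taking $v=\min(w,\lambda)$ in \eqref{EQ_W} gives $c\lambda^2\le\lambda\mu(4B)$. By Harnack's inequality, $G(B)\le\int_Bh\le Cr^2\lambda$.
\end{proof}

\section{Stability of the Dimension}\label{SEC_STAB}

\subsection{Blow-up Limits.}
The first lemma produces limits with constant coefficients. The second relates them to harmonic measure. Write $B_\rho:=B(0,\rho)$ for $\rho>0$.

\begin{LEM}[Compactness]\label{L_COMP}
Consider a sequence of coefficients and domains that satisfy \A{A} with the same $n$ and $\Lambda$, and index the associated objects by $j$. Let $y_j\notin\Omega_j$, $\lambda_j>0$ and $4\rho_j\le r_{0,j}$. Assume that
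\[
\rho_j\to0,\qquad \osc_j(y_j,2\rho_j)\to0,\qquad \sup_j\lambda_j^{-1}\Pi_j(y_j,4\rho_j)<\infty .
\]
Put $\hat\mu_j(E):=\lambda_j^{-1}\mu_j(y_j+\rho_jE)$ and $\hat G_j(E):=\lambda_j^{-1}\rho_j^{-2}G_j(y_j+\rho_jE)$. Along a subsequence, $\hat\mu_j\to\mu_\infty$ and $\hat G_j\to g\,dx$ vaguely in $B_2$. After a linear change of variables, $g$ is a nonnegative subharmonic function and $\mu_\infty$ is a positive multiple of $\Delta g$. In particular,
\begin{equation}\label{SUBMEAN}
g(x)\le Cs^{-n}\int_{B(x,s)}g\qquad\text{whenever }B(x,s)\subset B_2 .
\end{equation}
\end{LEM}

\begin{proof}
The rescaled measures have bounded mass in $B_4$. Pass to a subsequence along which they converge to $\mu_\infty$ and $G_\infty$, and along which the symmetric parts of the means of $a_j$ on $B(y_j,2\rho_j)$ converge to some $\bar a$. Lemma \ref{L_FROZEN} gives $\int\varphi\,d\mu_\infty=\int\Tr(\bar aD^2\varphi)\,dG_\infty$ for $\varphi\in C_c^2(B_2)$. In the variable $\bar a^{-1/2}x$, the distribution $G_\infty$ thus has nonnegative Laplacian, and so it is given by a subharmonic function. This function is the pointwise limit of its averages, hence nonnegative.
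\end{proof}

\begin{LEM}[The limit measure on the zero set]\label{L_ZERO}
Let $g$ and $\mu_\infty$ be as in Lemma \ref{L_COMP}. Let $F$ be relatively closed in $B_2$, with $g=0$ on $F$.
\begin{trivlist}
\item[\textup{(i)}] The measure $\mu_\infty|_F$ is carried by a set of dimension at most $d_n$.
\item[\textup{(ii)}] If $n=2$ and the components of $B_2\setminus F$ are simply connected, then $\mu_\infty|_F$ charges no set of dimension less than $1$.
\end{trivlist}
\end{LEM}

\begin{proof}
After the linear change of variables, the ball becomes an ellipsoid $O$, and we may assume $\mu_\infty=\Delta g$. Put $V:=O\setminus F$. As $g$ is subharmonic and locally bounded, $g\in H^1_{\rm loc}(O)$ and $\mu_\infty$ charges no set of zero capacity.

Let $0\le\chi\in C_c^\infty(O)$. By upper semicontinuity, $\{\chi g\ge t\}$ is a compact subset of $V$ for every $t>0$. Hence $\chi g=\lim_{t\to0}(\chi g-t)_+$ belongs to $H^1_0(V)$. Also,
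\[
\Delta(\chi g)=\chi\mu_\infty+f,\qquad f:=2\langle\nabla\chi,\nabla g\rangle+g\Delta\chi\in L^2,
\]
and $f=0$ almost everywhere outside $V$.

Given $0\le\varphi\in C_c^\infty(\R^n)$, let $v\in\varphi+H_0^1(V)$ be harmonic in $V$. Then $v\ge0$, and $v=\varphi$ quasi-everywhere on $F$. For $x\in V$ we have $v(x)=\int\varphi\,d\omega^x$, where $\omega^x$ is the harmonic measure of the component of $V$ that contains $x$. Since $\int\langle\nabla v,\nabla(\chi g)\rangle=0$,
\[
\int_F\varphi\chi\,d\mu_\infty\le\int v\chi\,d\mu_\infty=-\int_Vvf\le\int_V|f(x)|\Big(\int\varphi\,d\omega^x\Big)dx .
\]
So a Borel set which is null for the harmonic measure of every component of $V$ is null for $\mu_\infty|_F$. There are countably many components. Thus (i) follows from the definition of $d_n$, and (ii) from Makarov's theorem.
\end{proof}

\subsection{The Upper Bound: Proof of Theorem \ref{T1}.}
We first show that, starting from any given scale, only a small part of the mass can decay with an exponent larger than $d_n$ at all smaller scales. Put $L_1:=5L+2$, with $L$ as in Lemma \ref{L_DECAY}.

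\begin{PROP}[Fast decay at all scales is rare]\label{P_FAST}
For $\alpha>d_n$ and $\eta>0$ there is $\varepsilon=\varepsilon(n,\Lambda,\alpha,\eta)>0$ such that the following holds under \A{A}. Let $r\le\min(\varepsilon,r_0)$ and $\lambda>0$. Let $K\subset\partial\Omega$ be compact, of diameter at most $r/L_1$, and suppose that
\[
\osc(y,s)\le\varepsilon,\qquad\mu(B(y,s))\le\lambda(s/r)^\alpha\qquad\text{for all }y\in K,\ 0<s\le r .
\]
Then $\mu(K)\le\eta\lambda$.
\end{PROP}

\begin{proof}
Otherwise there is a sequence of counterexamples with $\varepsilon_j\to0$. Pick $y_j\in K_j$, put $\rho_j:=r_j/L_1$, and rescale as in Lemma \ref{L_COMP}. The rescaled set $\hat K_j$ lies in $\overline B_1$, and $\hat\mu_j(B_{L_1})\le1$. The measure $\nu_j:=\hat\mu_j|_{\hat K_j}$ has mass in $(\eta,1]$. A ball of radius $s$ that meets $\hat K_j$ lies in a ball of radius $2s$ centered on $\hat K_j$. Since $L_1\ge2$ and $\alpha\ge n-1$, it follows that
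\begin{equation}\label{FROST}
\nu_j(B(x,s))\le\min(1,s^\alpha)\le s^{n-1}\qquad\text{for all }x\in\R^n,\ s>0 .
\end{equation}
For large $j$, apply Lemma \ref{L_DECAY} to the measure $\rho_j^{n-1}\lambda_j^{-1}\mu_j|_{K_j}$ and the radius $\rho_js$. As $\hat K_j+\overline B_{5L}\subset B_{L_1}$, this gives
\begin{equation}\label{VANISH}
\int\hat G_j(B(y,s))\,d\nu_j(y)\le Cs^{n+1},\qquad0<s\le5 .
\end{equation}
The choice $s=5$ shows that $\hat G_j(B_4)\le C/\eta$. So Lemma \ref{L_COMP} applies and yields $g$ and $\mu_\infty$.

We may also assume that $\nu_j\to\nu$ weakly. The measure $\nu$ is supported in $\overline B_1$, has mass at least $\eta$, and satisfies $\nu\le\mu_\infty$. It inherits \eqref{FROST}, so it charges no set of dimension less than $\alpha$. For $s<1$ the bound \eqref{VANISH} passes to the limit, because its left-hand side is the product measure of an open set. With \eqref{SUBMEAN}, it gives $\int g\,d\nu\le Cs$. Letting $s\to0$, we see that $g=0$ $\nu$-almost everywhere.

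Choose a compact set $F\subset\{g=0\}$ with $\nu(F)>0$. By Lemma \ref{L_ZERO}(i), the measure $\nu|_F\le\mu_\infty|_F$ is carried by a set of dimension at most $d_n<\alpha$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
We may assume $\delta\le1$. Put $\alpha:=d_n+\delta/2$. Let $\eta=\eta(n,\Lambda,\delta)$ be chosen below, and take $\varepsilon$ from Proposition \ref{P_FAST}. Suppose that the first assertion fails. Then there are $r_1>0$ and a compact subset $E$ of the support of $\mu$, with $\mu(E)>0$, such that
\[
\osc(y,s)\le\varepsilon,\qquad\mu(B(y,s))\le s^{\alpha+\delta/2}\qquad\text{for all }y\in E,\ s\le r_1 .
\]
Choose $k_0$ such that $2^{-k_0}\le\min(\varepsilon,r_0,r_1)$ and $\mu(E+B(0,2^{1-k_0}))\le2\mu(E)$. For $y\in E$ and $k\ge k_0$, put
\[
\phi_k(y):=2^{k\alpha}\mu(B(y,2^{-k})),\qquad\phi^*_k(y):=\sup_{j\ge k}\phi_j(y),\qquad E_k:=\{y\in E:\phi_k(y)=\phi_k^*(y)\}.
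\]
Then $0<\phi_k^*\le2^{-k\delta/2}$ on $E$, and $\phi^*_{k+1}=\phi^*_k$ on $E\setminus E_k$. We show that the sets $E_k$ are too small to produce this decay.

Fix $k\ge k_0$ and tile $\R^n$ by half-open cubes $Q$ of diameter $2^{-k}/L_1$. Put $Q^+:=Q+B(0,2^{-k})$, and consider a cube with $\mu(Q)>0$. For $y\in E_k\cap Q$ and $s\le2^{-k}$, the definition of $E_k$ gives $\mu(B(y,s))\le2^\alpha(2^ks)^\alpha\mu(Q^+)$. Proposition \ref{P_FAST}, applied to the compact subsets of $E_k\cap Q$, yields
\begin{equation}\label{RARE}
\mu(E_k\cap Q)\le2^\alpha\eta\,\mu(Q^+).
\end{equation}
For the same $y$ we have $Q\subset B(y,2^{-k-1})$, and so
\[
\log\frac{\phi_k^*(y)}{\phi^*_{k+1}(y)}\le\log\frac{\phi_k(y)}{\phi_{k+1}(y)}\le\log\frac{\mu(Q^+)}{\mu(Q)}\le\Big(\frac{\mu(Q^+)}{\mu(Q)}\Big)^{1/2}.
\]
Using first $\mu(E_k\cap Q)\le\mu(Q)$ and then \eqref{RARE}, we get
\[
\int_{E\cap Q}\log\frac{\phi_k^*}{\phi^*_{k+1}}\,d\mu\le\mu(E_k\cap Q)^{1/2}\mu(Q^+)^{1/2}\le C\sqrt\eta\,\mu(Q^+).
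\]
The sets $Q^+$ have overlap bounded in terms of $n$ and $L_1$, and $Q^+\subset E+B(0,2^{1-k})$ when $Q$ meets $E$. Summing over these cubes, we find $C_1=C_1(n,\Lambda)$ such that
\[
\int_E\log\frac{\phi_k^*}{\phi^*_{k+1}}\,d\mu\le C_1\sqrt\eta\,\mu(E),\qquad k\ge k_0 .
\]
Summation over $k_0\le k<J$ gives
\[
\int_E\log\phi^*_{k_0}\,d\mu+\tfrac12J\delta\,(\log2)\,\mu(E)\le C_1J\sqrt\eta\,\mu(E).
\]
The first term is finite: $\phi_{k_0}$ is positive and lower semicontinuous on the compact set $E$, hence bounded below by a positive number. Dividing by $J$ and letting $J\to\infty$, we obtain $\delta\log2\le2C_1\sqrt\eta$. This is false for $\eta:=(\delta/(4C_1))^2$, and the first assertion is proved.

Letting $\delta\to0$ along a sequence, we get $\dl\le d_n$ at $\mu$-almost every point outside $\Sigma$. The remaining assertions follow.
\end{proof}

\subsection{The Lower Bound: Proof of Theorem \ref{T2}.}\label{SEC_LOW}
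In this section $n=2$ and all domains are simply connected. We begin with the counterpart of Proposition \ref{P_FAST}.

\begin{PROP}[Slow decay over many scales is rare]\label{P_SLOW}
For $\alpha\in(0,1)$ and $\eta>0$ there are $\varepsilon>0$ and an integer $N\ge1$, depending only on $\Lambda,\alpha,\eta$, such that the following holds under \A{A}. Let $y\in\partial\Omega$ and $16r\le\min(\varepsilon,r_0)$, with $\osc(y,2r)\le\varepsilon$. Put $\lambda:=\mu(B(y,16r))$. Let $K\subset\partial\Omega\cap\overline B(y,r)$ be compact, and suppose that
\[
\mu(\overline B(x,2^{-i}r))\ge\eta\lambda2^{-i\alpha}\qquad\text{for all }x\in K,\ 1\le i\le N .
\]
Then $\mu(K)\le\eta\lambda$.
\end{PROP}

\begin{proof}
Take a sequence of counterexamples with $\varepsilon_j\to0$ and $N_j\to\infty$. Then $\lambda_j>0$, and $\Pi_j(y_j,4r_j)\le C\lambda_j$ by Lemma \ref{L_SC}. So Lemma \ref{L_COMP} applies with $\rho_j=r_j$. Denote the rescaled sets by $\hat K_j$ and $\hat\Omega_j$. Along a subsequence, $\hat K_j\to K_\infty$ and $\overline B_2\setminus\hat\Omega_j\to F$ in the Hausdorff metric, where $K_\infty\subset F\cap\overline B_1$. By upper semicontinuity of the mass of compact sets,
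\[
\mu_\infty(K_\infty)\ge\eta,\qquad\mu_\infty(\overline B(x,2^{-i}))\ge\eta2^{-i\alpha}\quad\text{for all }x\in K_\infty,\ i\ge1 .
\]
The second bound implies $\dim K_\infty\le\alpha<1$.

Let $x\in F\cap B_2$. Lemma \ref{L_SC}, applied at points outside $\hat\Omega_j$ that tend to $x$, gives $\int_{B(x,s)}g\le Cs^2\mu_\infty(\overline B(x,4s))$ for small $s$. By \eqref{SUBMEAN}, $g(x)\le C\mu_\infty(\{x\})$. This is zero, since $\mu_\infty$ charges no set of zero capacity.

Suppose that a Jordan curve in $B_2\setminus F$ surrounded a point of $F$. For large $j$ it would lie in $\hat\Omega_j$ and surround a point outside $\hat\Omega_j$, which is impossible. So the components of $B_2\setminus F$ are simply connected. Lemma \ref{L_ZERO}(ii) now gives $\mu_\infty(K_\infty)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We may assume $\delta<1$. Choose an integer $\ell$ with $200\cdot2^{-\ell}\le\delta/20$, and put
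\[
\alpha:=1-\delta/2,\qquad H:=2^{20\ell/\delta},\qquad\eta:=\delta/(4H).
\]
Take $\varepsilon$ and $N$ from Proposition \ref{P_SLOW}. By Borel's theorem on normal numbers and Fubini's theorem, we can place the origin so that both coordinates of $\mu$-almost every point are normal in base $2$. Let $Q_k(x)$ be the dyadic square of side $2^{-k}$ that contains $x$, and let $\mathcal D_k$ be the $\sigma$-field generated by these squares. Here $Q^+$ denotes the square concentric with $Q$ and $100$ times as wide.

Let $A_k\in\mathcal D_{k+N}$ be the set of points $x$ with the following three properties:
\begin{trivlist}
\item[(a)] $\mu(Q_{k+i}(x))\ge2^{-i\alpha}\mu(Q_k(x))$ for $1\le i\le N$;
\item[(b)] $\mu(Q_k(x)^+)\le H\mu(Q_k(x))$;
\item[(c)] $Q_k(x)$ contains a point $y\in\partial\Omega$ with $\osc(y,2^{2-k})\le\varepsilon$.
\end{trivlist}

\textbf{The events $A_k$ are infrequent.} Let $k$ be large, and let $Q$ be a square of generation $k$ that meets $A_k$. Take $y$ as in (c) and $r=2^{1-k}$. Then $B(y,16r)\subset Q^+$, so that $\lambda\le H\mu(Q)$. By (a), Proposition \ref{P_SLOW} applies to every compact subset of $A_k\cap Q\cap\partial\Omega$. Hence $\mu(A_k\,|\,\mathcal D_k)\le\eta H=\delta/4$.

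Along each residue class modulo $N$, the variables $\mathbf 1_{A_k}-\mu(A_k\,|\,\mathcal D_k)$ are bounded martingale differences. By the strong law of large numbers, the set $\{k:x\in A_k\}$ has upper density at most $\delta/4$ for $\mu$-almost every $x$.

\textbf{They are frequent where the dimension is small.} The sum of $\mu(Q^+)$ over one generation is at most $C$. By Markov's inequality and the Borel--Cantelli lemma, almost every $x$ satisfies $\mu(Q_k(x)^+)\le k^2\mu(Q_k(x))$ for large $k$. Take such an $x\in\partial\Omega$ with normal coordinates, and suppose that $\osc(x)<\varepsilon$ and $\dl(x)<1-\delta$. Write $Q_k=Q_k(x)$. There are arbitrarily large $J$ with $\mu(Q_J)\ge2^{-(1-\delta)J}$. For such $J$ we count the indices $k<J$ with $x\in A_k$.

Put $u_k:=\log_2\mu(Q_k)+k\alpha$ and $v_k:=\min_{k\le j\le J}u_j$. Then $v_0\le0$ and $v_J\ge\delta J/2$. If $v_{k+1}>v_k$, then $u_k=v_k$ and $v_{k+1}-v_k\le u_{k+1}-u_k\le1$. So $u_k=v_k$ for at least $\delta J/2$ indices $k<J$. All but at most $N$ of them satisfy (a).

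Property (b) holds as soon as $Q_k^+\subset Q_{k-\ell}$ and $\mu(Q_{k-\ell})\le H\mu(Q_k)$. By normality, the inclusion fails on a set of indices of density at most $200\cdot2^{-\ell}\le\delta/20$. Moreover,
\[
\sum_{k=\ell}^J\log_2\frac{\mu(Q_{k-\ell})}{\mu(Q_k)}\le\ell\log_2\frac1{\mu(Q_J)}\le\ell J,
\]
and the terms are nonnegative. So the inequality fails for at most $\delta J/20$ of these indices.

Property (c) holds for all large $k$, with $y=x$. Altogether, $\{k:x\in A_k\}$ has upper density at least $\delta/2-\delta/10>\delta/4$. By the first step, such points $x$ form a $\mu$-null set.
\end{proof}

\subsection{Fractional Differentiability: Proof of Theorem \ref{T3}.}

\subsubsection{The Bound.}
By Theorem \ref{T1}, it suffices to prove $\dim\Sigma\le n-\theta$. Fix $\kappa>0$ and a ball $B$. If $x\in B$ and $\osc(x)>\kappa$, then by Jensen's inequality there are infinitely many $k$ for which the dyadic cube $Q\ni x$ of side $2^{-k}$ satisfies
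\[
\int_{3Q}\int_{3Q}|a(z)-a(z')|^p\,dz\,dz'\ge c\,\kappa^p2^{-2kn}.
\]
By \eqref{NIK}, the sum of these double integrals over the cubes of generation $k$ that meet $B$ is $O(2^{-k(n+\theta)})$. So only $O(2^{k(n-\theta)})$ of those cubes satisfy the inequality. The points that lie in infinitely many such cubes form a set of dimension at most $n-\theta$. A countable union over $\kappa$ and $B$ gives the claim.

\subsubsection{Optimality.}
The choice $a=I$ shows that the supremum is at least $d_n$. It remains to construct, for $\theta\in(0,1)$, an example with $\dim\mu\ge n-\theta$. We use a quasiconformal change of variables, as in \cite{CFK,Swe}, and check the regularity of the resulting matrix.

Put $\beta:=2-\theta$. Let $\Gamma$ be the von Koch snowflake in which each segment is replaced by four segments $4^{-1/\beta}$ times as long, and let $\Omega'$ be its inner domain. The curve $\Gamma$ is a quasicircle \cite{Roh}. By self-similarity, its natural parametrization $\gamma$ by the unit circle satisfies $|\gamma(\xi)-\gamma(\xi')|\asymp|\xi-\xi'|^{1/\beta}$. In particular, the $r$-neighborhood of $\Gamma$ has area $O(r^\theta)$. In the rest of the proof, constants may depend on the example.

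Let $f$ map $\Omega'$ conformally onto the unit disc. Let $\Psi$ be the Douady--Earle extension \cite{DE} of the quasisymmetric circle homeomorphism $\gamma^{-1}\circ f^{-1}$. It is a smooth quasiconformal diffeomorphism of the disc. This extension commutes with the automorphisms of the disc and depends continuously, in the $C^\infty$ topology, on the boundary map. Normalized quasisymmetric maps with a given constant form a compact family. It follows that the gradient of the complex dilatation of $\Psi$ at $z$ is at most $C/(1-|z|)$.

Put $\Phi:=\Psi\circ f$ and
\[
a':=\det(D\Phi)\,(D\Phi^*D\Phi)^{-1}\ \text{ in }\Omega',\qquad a':=I\ \text{ elsewhere}.
\]
This matrix is symmetric, bounded and uniformly elliptic. In $\Omega'$ it is a smooth function of the complex dilatation of $\Phi$, so Koebe's distortion theorem gives $|\nabla a'|\le C/\dist(\cdot,\Gamma)$ off $\Gamma$. Since $\theta<1$, for every disc $B$,
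\[
\int_B|a'(x+h)-a'(x)|^p\,dx\le C\int_B\min\Big(1,\frac{|h|}{\dist(x,\Gamma)}\Big)dx=O(|h|^\theta).
\]

Composition with $\Phi$ turns the Dirichlet integral into $\int\langle a'\nabla\,\cdot\,,\nabla\,\cdot\,\rangle$. Hence $v:=\min(1,-\log|\Phi|)$ is a positive supersolution of $\dv(a'\nabla\,\cdot\,)$ that belongs to $H^1_0(\Omega')$. The map $\Phi$ extends quasiconformally to the plane, so it is quasisymmetric, and it equals $\gamma^{-1}$ on $\Gamma$. Given $x\in\Omega'$ near $\Gamma$, choose $y,y'\in\Gamma$ with $|x-y|=|y'-y|=\dist(x,\Gamma)$. Then
\[
v(x)\le C|\Phi(x)-\Phi(y)|\le C|\Phi(y')-\Phi(y)|\le C\dist(x,\Gamma)^\beta .
\]

Now let $\Omega:=\Omega'\times(-1,1)^{n-2}$, and let $a$ be block diagonal with blocks $a'$ and $I_{n-2}$. Then \eqref{NIK} holds. Regard $v$ as a function on $\Omega$. As $g_\Omega$ is bounded and $v$ is bounded below near $B_0$, the comparison principle in $\Omega\setminus B_0$ gives $g_\Omega\le Cv$. By \eqref{DYN_D} and Caccioppoli's inequality, for $y$ in the lateral boundary $\Gamma\times(-1,1)^{n-2}$ and small $r$,
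\[
\mu(B(y,r))\le Cr^{n-2}\sup_{B(y,4r)}g_\Omega\le Cr^{n-2+\beta}=Cr^{n-\theta}.
\]
These balls have positive $\mu$-measure. Otherwise $g_\Omega$ would be a nonnegative solution in one of them, positive in $\Omega$ and zero on an open subset, against Harnack's inequality. Thus $\dl\ge n-\theta$ on a set of positive measure, and $\dim\mu\ge n-\theta$. \qed

\begin{thebibliography}{99}

\bibitem{ABG} M. Albert, M. Badger and A. Genschaw, One-ring Bourgain alternative and a 5-decimal bound on the dimension of harmonic measure. Preprint, arXiv:2610.28037 (2026).

\bibitem{AM} J. Azzam and M. Mourgoglou, Tangent measures of elliptic measure and applications. \textit{Anal. PDE} \textbf{12} (2019) 1891--1941.

\bibitem{Bass} R.F. Bass, \textit{Diffusions and Elliptic Operators}. Springer (1998).

\bibitem{Bou} J. Bourgain, On the Hausdorff dimension of harmonic measure in higher dimension. \textit{Invent. Math.} \textbf{87} (1987) 477--483.

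\bibitem{CFK} L. Caffarelli, E. Fabes and C. Kenig, Completely singular elliptic-harmonic measures. \textit{Indiana Univ. Math. J.} \textbf{30} (1981) 917--924.

\bibitem{DE} A. Douady and C. Earle, Conformally natural extension of homeomorphisms of the circle. \textit{Acta Math.} \textbf{157} (1986) 23--48.

\bibitem{FS} E. Fabes and D. Stroock, The $L^p$-integrability of Green's functions and fundamental solutions for elliptic and parabolic equations. \textit{Duke Math. J.} \textbf{51} (1984) 997--1016.

\bibitem{Fal} K. Falconer, \textit{Techniques in Fractal Geometry}. Wiley (1997).

\bibitem{Fur} H. Furstenberg, Ergodic fractal measures and dimension conservation. \textit{Ergodic Theory Dynam. Systems} \textbf{28} (2008) 405--422.

\bibitem{GT} D. Gilbarg and N. Trudinger, \textit{Elliptic Partial Differential Equations of Second Order}, 2nd ed. Springer (1983).

\bibitem{Gui} I. Guill\'en-Mola, The Hausdorff dimension of planar elliptic measures via quasiconformal mappings. arXiv:2407.21145 (2024).

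\bibitem{GPT} I. Guill\'en-Mola, M. Prats and X. Tolsa, The dimension of planar elliptic measures arising from Lipschitz matrices in Reifenberg flat domains. \textit{Anal. Math. Phys.} \textbf{15} (2025), article 106.

\bibitem{HKM} J. Heinonen, T. Kilpel\"ainen and O. Martio, \textit{Nonlinear Potential Theory of Degenerate Elliptic Equations}. Oxford University Press (1993).

\bibitem{HS} M. Hochman and P. Shmerkin, Local entropy averages and projections of fractal measures. \textit{Ann. of Math.} \textbf{175} (2012) 1001--1059.

\bibitem{JW} P. Jones and T. Wolff, Hausdorff dimension of harmonic measures in the plane. \textit{Acta Math.} \textbf{161} (1988) 131--144.

\bibitem{KPT} C. Kenig, D. Preiss and T. Toro, Boundary structure and size in terms of interior and exterior harmonic measures in higher dimensions. \textit{J. Amer. Math. Soc.} \textbf{22} (2009) 771--796.

\bibitem{Kry} N.V. Krylov, \textit{Controlled Diffusion Processes}. Springer (1980).

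\bibitem{Mak} N.G. Makarov, On the distortion of boundary sets under conformal mappings. \textit{Proc. London Math. Soc.} \textbf{51} (1985) 369--384.

\bibitem{MM} L. Modica and S. Mortola, Construction of a singular elliptic-harmonic measure. \textit{Manuscripta Math.} \textbf{33} (1980) 81--98.

\bibitem{Pli} V.A. Pliss, On a conjecture of Smale. \textit{Differ. Uravn.} \textbf{8} (1972) 268--282.

\bibitem{Roh} S. Rohde, Quasicircles modulo bilipschitz maps. \textit{Rev. Mat. Iberoam.} \textbf{17} (2001) 643--659.

\bibitem{Swe} C. Sweezy, The Hausdorff dimension of elliptic measure---a counterexample to the Oksendahl conjecture in $\R^2$. \textit{Proc. Amer. Math. Soc.} \textbf{116} (1992) 361--368.

\bibitem{Wol93} T. Wolff, Plane harmonic measures live on sets of $\sigma$-finite length. \textit{Ark. Mat.} \textbf{31} (1993) 137--172.

\bibitem{Wol95} T. Wolff, Counterexamples with harmonic gradients in $\R^3$, in \textit{Essays on Fourier Analysis in Honor of Elias M. Stein}. Princeton University Press (1995) 321--384.

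\bibitem{Gap} \textit{A dimension-independent gap for harmonic measure}. Preprint, arXiv:2612.11001 (2026).

\bibitem{Drop} \textit{Universal dimension drop for harmonic measure}. Preprint, arXiv:2612.15393 (2026).

\end{thebibliography}
\end{document}
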